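\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,cite}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Singularities cannot erase their vorticity]{Navier--Stokes singularities cannot erase their vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a suitable weak solution of the three-dimensional Navier--Stokes equations whose vorticity vanishes on some open set at time $T$ has no singular point at time $T$. The statement is local and assumes only the energy-class bounds. It removes the scale-invariant bounds and the decay at infinity from the rigidity argument of Escauriaza, Seregin and \v{S}ver\'ak. We deduce a one-scale regularity criterion for arbitrarily large solutions in which only the final value is small. We also show that $\int|u|^2|x-x_0|^{-1}dx$ tends to infinity at every point $x_0$ of blow-up, and that a periodic suitable weak solution cannot come to rest in finite time. The main difficulty is that the drift in the vorticity equation is supercritical.
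\end{abstract}

\maketitle

\section{Introduction}
This paper is about weak solutions of the Navier--Stokes equations (NSE) in three dimensions,
\begin{equation}\label{nse}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,
\end{equation}
and about the state in which a singularity leaves the vorticity $\omega=\curl u$. The equations are invariant under $u\mapsto\lambda u(\lambda x,\lambda^2t)$. Much of what is known about singularities comes from rescaling them and combining two principles.

The first principle is compactness: a limit of singular solutions is singular. It gives minimal blow-up data in $\dot H^{1/2}$ \cite{RuSv} and in $L^3$ \cite{JS1}; see also \cite{GKP1}. It is local, and it needs only an energy bound at one scale.

The second is the rigidity principle of Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}: a singular solution cannot have zero final value. It gives the blow-up of the $L^3$ norm \cite{ESS,Seregin} and of other critical norms \cite{Phuc,WZ,GKP2,AB1,AB2}, and its quantitative form gives blow-up rates \cite{Tao2,BP}. This principle is not local. Its proof needs the solution to be bounded in a half-space or outside a ball (in the quantitative form, in a very wide annulus). Such a region is obtained from a scale-invariant bound or from decay at infinity. Backward uniqueness for bounded mild solutions is studied in \cite{LYY}.

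One would like to know whether rigidity holds under the same hypotheses as compactness. Could a singularity, of any type, destroy all the vorticity around it at the moment it forms? The linear theory in the regular region does not exclude this, since a solution of the heat equation on a bounded set can be driven to zero by a source with arbitrarily small support. We show that it cannot happen. The terminology is recalled in Section 2.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be open and connected, and let $(u,p)$ be a suitable weak solution in $\Omega\times(T_0,T)$. Suppose that $\omega(\cdot,T)$ vanishes in a nonempty open subset of $\Omega$, or only that it vanishes to infinite order at one regular point. Then every point of $\Omega\times\{T\}$ is regular, and $\omega(\cdot,T)=0$ in $\Omega$.
\end{theorem}

There is no assumption on the rate of blow-up, and $T$ need not be the first singular time. One cannot conclude that $\omega$ vanishes before $T$: take $u=(0,0,\theta(x_1,t))$, where $\theta$ is a Tychonoff solution of the heat equation vanishing for $t\ge T$. The two principles now combine to give the following criterion.

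\begin{theorem}\label{thm:eps}
For every $M<\infty$ there are $\epsilon,r\in(0,1)$ with the following property. If $(u,p)$ is a suitable weak solution in $Q_1$ and
\[
\int_{Q_1}\big(|u|^3+|p|^{3/2}\big)\,dx\,dt\le M,\qquad \|\omega(\cdot,0)\|_{H^{-3}(B_{1/2})}\le\epsilon,
\]
then $|u|\le 1/r$ in $Q_r$.
\end{theorem}

The second condition holds if $u(\cdot,0)$ is small in $L^1(B_1)$. Theorem \ref{thm:eps} is a counterpart, at the final time, of the local smoothing near the initial time found by Jia and \v{S}ver\'ak \cite{JS2}. Smallness of the final value is used in \cite{WZ,AB1,BP} together with a bound on a critical norm. Here the solution is controlled at one scale only.

In Section 6 we give applications. At every singular point $(x_0,T)$ of a mild solution with $L^3$ data,
\begin{equation}\label{weighted}
\lim_{t\uparrow T}\int_{B_1(x_0)}\frac{|u(x,t)|^2}{|x-x_0|}\,dx=\infty .
\end{equation}
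This belongs to a family of criteria, centered at the single point $x_0$, which contains the theorem of Seregin \cite{Seregin} and its localization in \cite{AB2}. We also prove backward uniqueness of the zero solution among suitable weak solutions with no decay at infinity. In particular, a nonzero periodic suitable weak solution never vanishes identically at a later time. As far as we know, this was open.

The proof of Theorem \ref{thm:main} follows the \emph{edge} of the vorticity. This is the leftmost position $X(t)$ such that
\[
|\omega(x,t)|\le (x_1-X(t))^{-2}\qquad\text{for } x_1>X(t),
\]
after a localization. The key observation is that \emph{$X$ has bounded variation, across all singular times}. So on suitable intervals of length about $\tau$, at distance about $\tau$ from the final time, the edge typically moves with speed $o(1/(\tau\log\frac1\tau))$. On the other hand, the vanishing final value makes $\omega$ decay like $e^{-c(x_1-X)/\tau}$ at a fixed distance from the edge. We carry this decay to the edge through about $\log\frac1\tau$ scales. The total loss in the exponent is $o(1/\tau)$, which is just small enough. The resulting decay contradicts the definition of $X$.

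We use the a priori estimates of Foias, Guillop\'e and Temam \cite{FGT}. Tao \cite{Tao1} used such a bound on the total speed to move a cutoff in the enstrophy estimate, and Lemma \ref{lem:edge} is a pointwise relative of that argument. The convexity method of Section 3 comes from \cite{AN,Poon,EKPV}.

We do not decide whether singularities exist. Blow-up with a smooth force was obtained recently by OpenAI (see \cite{LR}), and a computer-assisted proof without force has been announced by Alp\"oge and Buckmaster (see the account in \cite{GYS}). Nothing below depends on these works. The constants in Theorem \ref{thm:eps} are not explicit, and we do not prove backward uniqueness for the difference of two weak solutions.

\medskip
\noindent
\textbf{Notation:} $B_r(x)$ is the open ball, $Q_r(x,t)=B_r(x)\times(t-r^2,t)$, and the center is omitted when it is the origin. We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$. Constants $C,c$ may change from line to line. In Sections 4 and 5 they may depend on the solution and on its localization, but on no other parameter unless this is indicated.

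\section{Suitable weak solutions}
\begin{definition}
A pair $(u,p)$ is a suitable weak solution in $\Omega\times(T_0,T)$ if:

\noindent i) for all compact $E\subset\Omega$ and $T_1\in(T_0,T)$ we have $u\in L^\infty(T_1,T;L^2(E))$, $\nabla u\in L^2(E\times(T_1,T))$ and $p\in L^{3/2}(E\times(T_1,T))$;

\noindent ii) \eqref{nse} holds in distributions, and so does
\[
(\partial_t-\Delta)\frac{|u|^2}{2}+|\nabla u|^2+\dv\Big(\Big(\frac{|u|^2}{2}+p\Big)u\Big)\le0 .
\]
\end{definition}

We take the representative of $u$ which is weakly continuous from $(T_0,T]$ to $L^2_{\rm loc}(\Omega)$. This defines $u(\cdot,T)$. A point $z\in\Omega\times(T_0,T]$ is \emph{regular} if $u$ is bounded in some $Q_r(z)$, and \emph{singular} otherwise. The next lemma collects results of \cite{CKN,Lin,LaSe,Serrin}.

\begin{lemma}\label{lem:ckn}
{\rm(i)} There is an absolute $\epsilon_0>0$ such that $r^{-2}\int_{Q_r}(|u|^3+|p|^{3/2})\le\epsilon_0$ implies $|u|\le C/r$ in $Q_{r/2}$.

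\noindent{\rm(ii)} The singular set is relatively closed in $\Omega\times(T_0,T]$ and has zero one-dimensional parabolic Hausdorff measure.

\noindent{\rm(iii)} On the regular set all spatial derivatives of $u$ are continuous in $(x,t)$, and
\begin{equation}\label{vort}
\partial_t\omega-\Delta\omega+u\cdot\nabla\omega-\omega\cdot\nabla u=0
\end{equation}
holds classically.
\end{lemma}

Since $\Delta u=-\curl\omega$, a point $z$ is regular if $\omega$ is bounded in some $Q_r(z)$.

\begin{lemma}[Compactness and stability]\label{lem:comp}
Let $(u_k,p_k)$ be suitable weak solutions in $Q_1$ with $\int_{Q_1}(|u_k|^3+|p_k|^{3/2})\le M$. There are a subsequence and a suitable weak solution $(u,p)$ such that, for all $r<1$, $u_k\to u$ in $L^3(Q_r)$ and $u_k(\cdot,0)\rightharpoonup u(\cdot,0)$ in $L^2(B_r)$. If $(0,0)$ is regular for $u$, then the $u_k$ with $k$ large are uniformly bounded in a fixed $Q_r$.
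\end{lemma}

\noindent\textbf{Proof:} The compactness is proved in \cite{Lin,RuSv}. The final values converge because $\partial_tu_k$ is bounded in $L^{3/2}_tW^{-1,3/2}_x(Q_r)$. The last assertion is also as in \cite{RuSv}, and we recall the argument. Put $C_k(r)=r^{-2}\int_{Q_r}|u_k|^3$ and $D_k(r)=r^{-2}\int_{Q_r}|p_k|^{3/2}$. Splitting $p_k$ into a singular integral and a harmonic function gives $D_k(\theta r)\le C\theta D_k(r)+C\theta^{-2}C_k(r)$. Fix $\theta$ with $C\theta\le\frac12$. As $u$ is bounded near the origin, $\lim_j\lim_kC_k(\theta^j)=0$, and hence $\lim_j\limsup_kD_k(\theta^j)=0$. Now apply Lemma \ref{lem:ckn}(i). \qed

\medskip
We will also need some estimates for a general vector field $v$. Write $\mathcal Dv=(\curl v,\dv v)$ and
\[
m_\delta(v)=\sup_{x\in\R^3}\frac1{|B_\delta|}\int_{B_\delta(x)}|v| .
\]
The interior $L^q$ estimates, and the interior Schauder estimate with exponent $\frac13$, give
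\begin{gather}
\|v\|_{L^\infty(B_{\delta/2}(x))}+\|\nabla v\|_{L^3(B_{\delta/2}(x))}\le C\big(m_\delta(v)+\delta\|\mathcal Dv\|_{L^\infty(B_\delta(x))}\big),\label{ell1}\\
|\nabla v(x)|\le C\Big(\delta^{-1}\|v\|_\infty+\|\mathcal Dv\|_{L^\infty(B_\delta(x))}+\delta^{\frac13}\|\mathcal Dv\|_{L^\infty(B_\delta(x))}^{\frac23}\|\nabla\mathcal Dv\|_\infty^{\frac13}\Big).\label{ell2}
\end{gather}
Moreover, if $v\in H^1(\R^3)$ and $\delta_j=4^{-j}\delta_0$, then with an absolute constant
\begin{equation}\label{square}
\sum_j\delta_j\,m_{\delta_j}(v)^2\le C\|\nabla v\|_2^2 .
\end{equation}
To see this, let $v_k$ be the Littlewood--Paley piece of $v$ at frequency $2^k$. By Bernstein's inequalities,
\[
m_\delta(v_k)\le\min\{\|v_k\|_\infty,\,C\delta^{-3/2}\|v_k\|_2\}\le C\delta^{-1/2}\min\{(2^k\delta)^{1/2},(2^k\delta)^{-1}\}\|\nabla v_k\|_2 ,
\]
and \eqref{square} follows from Schur's test.

\section{Logarithmic convexity}
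All our unique continuation estimates come from the next lemma. It will be applied to functions which are smooth and compactly supported in space and, with their spatial derivatives, $C^1$ in time. This justifies the differentiations in the proof.

\begin{lemma}\label{lem:convex}
Let $f$ be a nowhere vanishing path in a real Hilbert space, defined on an interval $J$, with
\[
f'=(S+A)f+R .
\]
Here $S(t)$ is symmetric, $A(t)$ is skew-symmetric, and $S'+SA-AS\ge\kappa$ for a constant $\kappa\ge0$. Put $q=\langle Sf,f\rangle/\|f\|^2$. Suppose that, for constants $L>0$ and $\epsilon\in(0,\frac14]$,
\[
q\le L,\qquad \|R\|\le\beta(t)\sqrt{L-q}\,\|f\|,\qquad\int_J\beta^2\,dt\le\epsilon .
\]
Let $t_1\in J$. Then
\begin{equation}\label{convex}
\log\|f(t)\|\ge\log\|f(t_1)\|+\frac\kappa4(t-t_1)^2-3\epsilon L|t-t_1|-\frac14
\end{equation}
for all $t\in J$ with $t\ge t_1$ if $q(t_1)\ge0$, and for all $t\in J$ with $t\le t_1$ if $q(t_1)<0$.
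\end{lemma}

\noindent\textbf{Proof:} Put $g=\log\|f\|$, $P=L-q$ and $\sigma=|t-t_1|$. Differentiating, we find $g'=q+\langle R,f\rangle/\|f\|^2$ and
\[
q'\|f\|^2=\langle(S'+SA-AS)f,f\rangle+2\|Sf-qf\|^2+2\langle Sf-qf,R\rangle\ge\kappa\|f\|^2-\tfrac12\|R\|^2 .
\]
Therefore
\[
P'\le-\kappa+\beta^2P,\qquad |g'-(L-P)|\le\beta\sqrt P\le\epsilon P+\frac{\beta^2}{4\epsilon}.
\]
If $P(t_1)\le L$ and $t\ge t_1$, Gronwall's inequality gives $P\le e^\epsilon L-\kappa\sigma$. Since $(1+\epsilon)e^\epsilon\le1+3\epsilon$, we obtain $g'\ge\kappa\sigma-3\epsilon L-\beta^2/(4\epsilon)$. If $P(t_1)>L$ and $t\le t_1$, it gives $P\ge e^{-\epsilon}(L+\kappa\sigma)$, and so $-g'\ge\frac12\kappa\sigma-2\epsilon L-\beta^2/(4\epsilon)$. In both cases we integrate from $t_1$. \qed

\medskip
The side on which \eqref{convex} holds does not depend on $J$. We can therefore use the lemma in a continuity argument, when its hypotheses are known only while $\|f\|$ stays above a threshold. The following estimate at regular points is known \cite{Poon,EF,ESS}. We include the proof, since it is short.

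\begin{lemma}\label{lem:gauss}
Suppose that $(\bar x,T)$ is regular and that all spatial derivatives of $\omega$ vanish there. Then there are $c,C>0$ such that $|\omega|+|\nabla\omega|\le Ce^{-c/(T-t)}$ in some $Q_r(\bar x,T)$.
\end{lemma}

\noindent\textbf{Proof:} Take $(\bar x,T)=(0,0)$. By \eqref{vort} and induction on $k$, we have $\partial_x^\alpha\omega(0,t)=O(|t|^k)$ for all $\alpha$ and $k$. Hence $|\omega|\le C_k(|x|^2+|t|)^k$ near the origin.

Let $\phi\in C_c^\infty(B_{2r})$ equal $1$ on $B_r$, where $r$ is small. Put $w(z,s)=(\phi\omega)(e^{-s/2}z,-e^{-s})$ and use the norm of $L^2(e^{-|z|^2/4}dz)$. Then $\|w(s)\|=O(e^{-ks})$ for every $k$, and
\[
\partial_sw=\Delta w-\tfrac z2\cdot\nabla w+R_0,\qquad \|R_0\|\le Ce^{-s/2}(\|\nabla w\|+\|w\|)+C\exp(-2ae^s),
\]
with $a=r^2/16$. Put $b=a/10$. We claim that $\|w(s)\|\le\exp(-be^s)$ for large $s$.

Suppose that this fails at a large $s_1$. Put $L=4be^{s_1}$, $f=e^{(L-1)s}w$, $S=\Delta-\frac z2\cdot\nabla+L-1$ and $A=0$. Then $L-q=1+\|\nabla w\|^2/\|w\|^2$. As long as $s\ge s_1-1$ and $\|w\|\ge\exp(-ae^s)$, Lemma \ref{lem:convex} applies with $\beta=Ce^{-s/2}$, $\kappa=0$ and $\epsilon=\frac1{12}$. It gives one of the bounds
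\begin{align*}
\log\|w(s_1+\sigma)\|&\ge-be^{s_1}(1+5\sigma)-\tfrac14&&(\sigma\ge0),\\
\log\|w(s_1-\sigma)\|&\ge-be^{s_1}+(3be^{s_1}-1)\sigma-\tfrac14&&(0\le\sigma\le1).
\end{align*}
Either bound keeps $\|w\|$ strictly above $\exp(-ae^s)$, so it holds in the whole stated range. The first contradicts the decay of $w$. The second, with $\sigma=1$, contradicts its boundedness. This proves the claim.

For $\rho\le\min\{r,2\sqrt b\}$ the claim gives $\int_{B_\rho}|\omega(x,t)|^2dx\le e^{-b/|t|}$. Interpolating with the bounds on higher derivatives completes the proof. \qed

\section{The edge of the vorticity}
In this section and the next we assume the hypotheses of Theorem \ref{thm:main}. The set of $x$ for which $(x,T)$ is regular is open, dense and connected, because its complement in $\Omega$ has zero length. The points of this set where $\omega(\cdot,T)$ vanishes to infinite order form a nonempty, relatively closed subset. By Lemma \ref{lem:gauss} this subset is open. Thus $\omega(\cdot,T)=0$ at every regular point.

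It remains to exclude singular points at time $T$. \emph{We suppose that there is one, and we will reach a contradiction.}

By Lemma \ref{lem:ckn}(ii), the spatial distances from this point to the nearby singular points form a compact null set. After a translation and a scaling we may therefore assume that $T=0$, that $(0,0)$ is singular, that $\overline B_1\subset\Omega$, and that for some $\rho<1$ and $\tau_0>0$ the set
\[
\Sigma\times[-\tau_0,0],\qquad\Sigma=\overline B_1\setminus B_\rho,
\]
consists of regular points. By Lemma \ref{lem:gauss} and compactness, $|\omega|+|\nabla\omega|\le Ce^{-c_0/|t|}$ on this set, for some $c_0>0$. Decreasing $\tau_0$, we may also assume that $|\omega|<\frac19$ there.

From now on, singular points are understood to lie in $\overline B_1\times[-\tau_0,0]$. They form a compact set. Its projections to the $t$-axis (the singular times) and to the $x_1$-axis are compact null sets.

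Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline B_\rho$. Put
\[
v=\chi u,\qquad\zeta=\chi\omega .
\]
The functions $\dv v$ and $\curl v-\zeta$ are supported in $\Sigma$, and all their spatial derivatives are bounded. Away from the singular points,
\begin{equation}\label{zeta}
\partial_t\zeta-\Delta\zeta+v\cdot\nabla\zeta-\zeta\cdot\nabla v=F,\qquad |F|\le Ce^{-c_0/|t|}\mathbf 1_\Sigma .
\end{equation}
The next lemma is a local version of the estimates in \cite{FGT}.

\begin{lemma}\label{lem:N}
There is a function $N\ge1$ in $L^1(-\tau_0,0)$ such that, at all non-singular times,
\[
\|\nabla v\|_2^2\le N,\qquad\|\nabla^jv\|_\infty\le N^{j+1}\quad(j\le2),\qquad\|\nabla^j\zeta\|_\infty\le N^{j+2}\quad(j\le1).
\]
\end{lemma}

\noindent\textbf{Proof:} For $m\ge1$ let $y_m=1+\|\nabla^{m-1}\zeta\|_2^2$. Then $y_1\in L^1(-\tau_0,0)$, $y_m\le Cy_{m+1}$ and $\|v\|_{H^m}^2\le Cy_m$. Let $(a,b)$ be a component of the set of non-singular times in $(-\tau_0,0)$, so that $b$ is a singular time.

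Up to a term with bounded spatial derivatives, $\partial_t\zeta-\Delta\zeta$ equals $-\curl\dv(v\otimes v)$. Since $\|v\otimes v\|_{H^m}\le C\|v\|_\infty\|v\|_{H^m}$, the energy estimate on $(a,b)$ gives
\begin{equation}\label{ym}
y_m'+y_{m+1}\le C(1+\|v\|_\infty^2)y_m .
\end{equation}
By the Gagliardo--Nirenberg inequality, $1+\|v\|_\infty^2\le Cy_1^{1-\frac1{2m}}y_{m+1}^{\frac1{2m}}$. Young's inequality then gives
\begin{equation}\label{ym2}
y_m'+\tfrac12y_{m+1}\le Cy_1\,y_m^{\frac{2m}{2m-1}} .
\end{equation}
Each $y_m$ is unbounded as $t\uparrow b$. Otherwise $y_1$ would be bounded near $b$, and \eqref{ym2} would make $y_2$, and hence $\|v\|_\infty^2$, integrable there. By \eqref{ym}, $y_2$ and $v$ would then be bounded, although $b$ is singular.

Divide \eqref{ym2} by $y_m^{2m/(2m-1)}$ and integrate up to times at which $y_m\to\infty$. This gives
\[
\int_a^by_{m+1}\,y_m^{-\frac{2m}{2m-1}}\,dt\le C\int_a^by_1\,dt .
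\]
Summing over the components, we see that the integrand on the left is in $L^1(-\tau_0,0)$. By H\"older's inequality and induction, $y_m^{1/(2m-1)}\in L^1(-\tau_0,0)$ for all $m$. Finally, $\|\nabla^jv\|_\infty\le C(y_{j+1}y_{j+2})^{1/4}$, so we may take $N=C\sum_{m\le4}y_m^{1/(2m-1)}$. \qed

\medskip
We now define the edge. On $\overline B_1\times[-\tau_0,0]$ put
\[
h(x,t)=\max\{-2,\ x_1-|\zeta(x,t)|^{-1/2}\}
\]
at regular points, where $h=-2$ if $\zeta=0$, and put $h(x,t)=x_1$ at singular points. Then $h$ is upper semicontinuous, it is locally Lipschitz on the regular set, and $h=-2$ for $x\in\Sigma$. Let
\[
X(t)=\max_{|x|\le1}h(x,t).
\]
The function $X$ is upper semicontinuous and $X(0)\ge0$. There are no singular points with $x_1>X(t)$, and
\begin{equation}\label{barrier}
|\zeta(x,t)|\le(x_1-X(t))^{-2}\qquad\text{for }x_1>X(t).
\end{equation}
The following lemma is the observation on which the proof rests.

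\begin{lemma}\label{lem:edge}
There is $C_*$ such that
\[
X(t_2)\le X(t_1)+C_*\int_{t_1}^{t_2}N\,dt\qquad\text{for }-\tau_0\le t_1<t_2\le0 .
\]
\end{lemma}

\noindent\textbf{Proof:} We first note that
\begin{equation}\label{left}
X(t)\le\limsup_{t'\uparrow t}X(t') .
\end{equation}
If the maximum at time $t$ is attained at a regular point, this follows from continuity. If it is attained at a singular point, it follows because $\zeta$ is unbounded in every backward neighborhood of that point.

Let $Z$ be the projection of the singular set to the $x_1$-axis, and suppose that $X(t)\notin Z$. Then all maximum points of $h(\cdot,t)$ are regular. By upper semicontinuity, at nearby times the maximum is attained in a fixed compact set of regular points. So $X$ is Lipschitz near $t$. We claim that $X'\le C_*N$ almost everywhere near $t$.

Consider a non-singular time at which $X'$ exists. If $X=-2$, then $X'=0$. Otherwise let $x$ be a maximum point and put $\delta=x_1-X$. Then $x\in B_\rho$, $|\zeta(x)|=\delta^{-2}$ and $N^{-1}\le\delta\le3$. By \eqref{barrier}, $|\mathcal Dv|\le C\delta^{-2}$ in $B_{\delta/2}(x)$. Hence \eqref{ell2} gives
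\[
|\nabla v(x)|\le C\big(N\delta^{-1}+\delta^{-2}+\delta^{1/3}\delta^{-4/3}N\big)\le CN/\delta .
\]
Equality holds in \eqref{barrier} at $x$, so there $\nabla|\zeta|=-2\delta^{-3}e_1$ and $\Delta|\zeta|\le6\delta^{-4}$. By \eqref{zeta}, $\partial_t|\zeta|\le\Delta|\zeta|-v\cdot\nabla|\zeta|+|\nabla v||\zeta|$ at $x$. Therefore
\[
X'=\partial_th(x,\cdot)=\tfrac12\delta^3\partial_t|\zeta|\le3\delta^{-1}+|v|+\tfrac12\delta|\nabla v|\le C_*N,
\]
as claimed.

It remains to cross $Z$. Given $\eta>0$, cover $Z$ by an open set $U\subset\R$ with $|U|\le\eta$. Put
\[
\Psi(a)=\big|[-2,a]\setminus U\big|,\qquad Y(t)=\Psi(X(t))-C_*\int_{t_1}^tN .
\]
Every $t<0$ has a right neighborhood on which $Y\le Y(t)$. If $X(t)\notin Z$, this follows from the claim, since $\Psi$ is nondecreasing and $1$-Lipschitz. If $X(t)\in Z$, it holds because $X$ is upper semicontinuous and $\Psi$ is constant near $X(t)$. Together with \eqref{left}, this shows that $Y\le Y(t_1)$ on $[t_1,0]$. Thus $X(t_2)\le X(t_1)+C_*\int_{t_1}^{t_2}N+\eta$, and we let $\eta\to0$. \qed

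\medskip
The function $H(t)=C_*\int_{-\tau_0}^tN-X(t)$ is thus bounded and nondecreasing. So $\nu=dH+(C_*+1)N\,dt$ is a \emph{finite} measure on $(-\tau_0,0)$, and
\begin{equation}\label{nu}
|X(t')-X(t)|+\int_t^{t'}N\le\nu([t,t'])\qquad(-\tau_0<t<t'<0).
\end{equation}

\section{The main theorem}
For small $\tau>0$ we put
\[
\lambda_0=\frac{c_0}{25\tau}.
\]
The decay of the vorticity to the right of the plane $x_1=b$ will be measured by
\[
\Phi(\lambda,b,t)=\big\|e^{\lambda(x_1-b)}\zeta(\cdot,t)\big\|_{L^2(\{x_1>b\})}.
\]
This quantity is nondecreasing in $\lambda\ge0$ and nonincreasing in $b$.

We will use the following computation twice. Let $0\le\psi(x_1)\le1$ be smooth, equal to $1$ for $x_1\ge b$, and zero near the singular points in the time interval considered. Let $\mu(t)\ge0$ be affine and increasing, and put
\begin{equation}\label{f}
f=\tau^5\psi\,e^{\mu(t)(x_1-b)}\zeta .
\end{equation}
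By \eqref{zeta}, $\partial_tf=(S+A)f+R$, where
\begin{gather*}
S=\Delta+\mu^2+\mu'(x_1-b),\qquad A=-2\mu\partial_1,\\
R=-v\cdot\nabla f+\mu v_1f+f\cdot\nabla v+\tau^5G,\\
G=e^{\mu(x_1-b)}\big(\psi F-2\psi'\partial_1\zeta-\psi''\zeta+\psi'v_1\zeta\big).
\end{gather*}
The exponential factor is at most $1$ on the support of $\psi'$. In $L^2(\R^3)$ we have
\begin{equation}\label{q}
S'+SA-AS=4\mu\mu',\qquad q=\mu^2+\mu'\langle x_1-b\rangle-\frac{\|\nabla f\|_2^2}{\|f\|_2^2},
\end{equation}
where $\langle\cdot\rangle$ is the mean with respect to the probability measure $|f|^2dx/\|f\|_2^2$.

The vanishing final value gives decay at a fixed distance from the edge. It is important that the rate $\lambda_0$ does not depend on this distance.

\begin{lemma}\label{lem:start}
Let $\gamma\in(0,1)$. If $\tau$ is small enough, depending on $\gamma$, then
\[
\Phi(\lambda_0,X(0)+2\gamma,t)\le\tau^{-5}\qquad\text{for }-4\tau\le t\le0 .
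\]
\end{lemma}

\noindent\textbf{Proof:} For $t$ near $0$ the set $\{x_1\ge X(0)+\gamma\}$ is free of singular points, and $v$, $\zeta$ and their gradients are bounded there by a constant $C_\gamma$. In \eqref{f} take $b=X(0)+2\gamma$, let $\psi$ vanish for $x_1\le b-\gamma$, and let $\mu=\lambda_0(5+t/\tau)$ on $[-5\tau,0]$.

On the support of $\zeta$ we have $x_1-b\le1$. Also $\mu\le c_0/(5\tau)\le c_0/|t|$. So \eqref{zeta} gives $\|G\|_2\le C_\gamma$. Put $L=26\lambda_0^2+\lambda_0/\tau\le C\tau^{-2}$. By \eqref{q}, $L-q\ge\lambda_0^2+\|\nabla f\|_2^2/\|f\|_2^2$. On any interval where $\|f\|_2\ge\tau$, Lemma \ref{lem:convex} therefore applies with $\beta=C_\gamma$, $\kappa=0$ and $\epsilon=5C_\gamma^2\tau$.

Now $f(0)=0$, and $\|f(-5\tau)\|_2\le C_\gamma\tau^5<\tau$ because $\mu(-5\tau)=0$. If $\|f(t_1)\|_2>\tau$, then $t_1$ lies in an interval on which $\|f\|_2\ge\tau$, with equality at both ends. By \eqref{convex},
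\[
\log\|f(t_1)\|_2\le\log\tau+15\epsilon L\tau+\tfrac14\le\log\tau+C'_\gamma .
\]
Thus $\|f\|_2\le1$ on $[-5\tau,0]$ for small $\tau$. Since $\mu\ge\lambda_0$ on $[-4\tau,0]$, the lemma follows. \qed

\medskip
The next lemma brings the decay four times closer to the edge, on a shorter time interval and with a small loss in the rate. We write $m_\delta(t)=m_\delta(v(\cdot,t))$.

\begin{lemma}\label{lem:step}
There is $K\ge1$ such that the following holds for all small $\tau$. Let $J=[t_0-s,t_0+s]\subset[-4\tau,-\tau]$, $a\ge-1$, $\tau\le\delta\le1$ and $\lambda\le\lambda_0$. Put $W=\delta/s$ and assume that
\begin{equation}\label{hyp}
X\le a+\delta\ \text{ on }J,\qquad\lambda\delta\ge K,\qquad KW\le\frac\lambda2,\qquad\int_J(m_\delta^2+\delta^{-2})\,dt\le\frac W\lambda .
\end{equation}
If $\Phi(\lambda,a+20\delta,t)\le\tau^{-5}$ for $t\in J$, then
\[
\Phi(\lambda-KW,a+5\delta,t)\le\tau^{-5}\qquad\text{for }|t-t_0|\le s/2 .
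\]
\end{lemma}

\noindent\textbf{Proof:} In \eqref{f} take $b=a+4\delta$, and let $\psi$ vanish for $x_1\le a+3\delta$, with $|\psi^{(i)}|\le C\delta^{-i}$. Let $\mu$ increase linearly on $J$ from $\lambda-KW$ to $\lambda-KW/2$. Then
\begin{equation}\label{kappa}
\mu\ge\frac\lambda2,\qquad\mu'=\frac{KW}{4s},\qquad4\mu\mu'\ge\kappa:=\frac{K\lambda\delta}{2s^2}.
\end{equation}
We will take $K\ge5$. The constants $C$ and $C_1$ below do not depend on $K$.

We first estimate $R$. By \eqref{barrier}, $|\zeta|\le\delta^{-2}$ and $|\mathcal Dv|\le C\delta^{-2}$ for $x_1\ge a+2\delta$ and $t\in J$. Cover $\{x_1\ge a+3\delta\}$ with bounded overlap by balls $B$ of radius $\delta/2$ centered in this set. On each of them we use \eqref{ell1} and
\[
\|f\|_{L^6(B)}\le C\big(\|\nabla f\|_{L^2(B)}+\delta^{-1}\|f\|_{L^2(B)}\big).
\]
Summing the squares and using $\delta^{-1}\le\lambda$, we get
\begin{equation}\label{R}
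\|R\|_2\le C(m_\delta+\delta^{-1})(\|\nabla f\|_2+\lambda\|f\|_2)+\tau^5\|G\|_2 .
\end{equation}
Next, test \eqref{zeta} with $\phi^2\zeta$, where $\phi(x_1)$ is a cutoff which rises from $0$ at $a+2\delta$ to $1$ at $a+3\delta$. Since $|\zeta|\le\delta^{-2}$ on its support and $v\in L^2_tH^1_x$, we obtain $\int_J\int\phi^2|\nabla\zeta|^2\le C\delta^{-6}$. In the term of $G$ containing $F$, we have $x_1-b\le2$ and $2\lambda_0\le c_0/(4\tau)$, so this term is bounded. As $v\in L^\infty_tL^2_x$, we conclude that
\begin{equation}\label{G}
\int_J\|G\|_2^2\,dt\le C\delta^{-8}\le C\tau^{-8}.
\end{equation}

We now bound $q$. The assumption on $\Phi$, and the bound $|\zeta|\le\delta^{-2}$ in the strip $a+3\delta\le x_1\le a+20\delta$, give
\begin{equation}\label{upper}
\|f\|_2\le\big\|e^{(\lambda-\mu)(x_1-b)_+}f\big\|_2\le2e^{16\lambda\delta}\le e^{17\lambda\delta}\qquad\text{on }J .
\end{equation}
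Consider a time at which $\|f\|_2\ge1$. By \eqref{upper} and Jensen's inequality, $(\lambda-\mu)\langle(x_1-b)_+\rangle\le17\lambda\delta$. Since $\lambda-\mu\ge KW/2$, it follows that
\[
\mu'\langle x_1-b\rangle\le\tfrac{17}2\lambda W\le\lambda^2 .
\]
With $L=3\lambda^2$, \eqref{q} now gives $L-q\ge\lambda^2+\|\nabla f\|_2^2/\|f\|_2^2$. By \eqref{R}, we have $\|R\|_2\le\beta\sqrt{L-q}\,\|f\|_2$ with
\[
\beta=C(m_\delta+\delta^{-1})+\lambda^{-1}\tau^5\|G\|_2 .
\]
Note that $W\ge\frac23$ and $\lambda\ge1$. So \eqref{hyp} and \eqref{G} give
\[
\int_J\beta^2\,dt\le\epsilon:=C_1W/\lambda .
\]
Fix $K\ge\max\{5,2C_1\}$, so that $\epsilon\le\frac14$, and so large that the polynomial
\[
\pi(\theta)=\tfrac K8\theta^2-9C_1\theta
\]
satisfies $\pi\ge-\frac18$ everywhere and $\pi(\frac12)\ge17$.

Suppose that $|t_1-t_0|\le s/2$ and $\log\|f(t_1)\|_2\ge\lambda\delta/2$. By Lemma \ref{lem:convex} and \eqref{kappa}, on one side of $t_1$ we have
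\[
\log\|f(t)\|_2\ge\lambda\delta\Big(\frac12+\pi\Big(\frac{|t-t_1|}s\Big)\Big)-\frac14
\]
as long as $\|f\|_2\ge1$ and $t\in J$. The right side is always positive, so the estimate continues up to $|t-t_1|=s/2$. There it contradicts \eqref{upper}.

Hence $\|f(t)\|_2\le e^{\lambda\delta/2}$ for $|t-t_0|\le s/2$. For $x_1>a+5\delta$ we have
\[
\mu(x_1-b)\ge\lambda\delta/2+(\lambda-KW)(x_1-a-5\delta),
\]
and the lemma follows. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:main}:} Let $\gamma\in(0,1)$ be small; it will be fixed in terms of $c_0$, $K$ and constants $C$ which do not depend on it. We then take $\tau=2^{-k}$ small in terms of $\gamma$, and write
\[
\ell=\log\frac1\tau,\qquad I=[-4\tau,-\tau],\qquad V=\frac\gamma{\tau\ell}.
\]

\emph{Choice of $\tau$.} The intervals $I$, for different $k$, have bounded overlap. Since $\nu$ is finite and $\sum1/k=\infty$, there are arbitrarily small $\tau$ with
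\begin{equation}\label{small}
\nu(I)\le\gamma^2/\ell .
\end{equation}
We consider only such $\tau$. Put $\delta_j=4^{-j}\gamma$, and let $n$ be the first index with $\delta_n\le1/(10V)$. For small $\tau$ we have
\[
\delta_n>\frac1{40V}\ge\tau,\qquad n+1\le\ell .
\]

\emph{Choice of a time.} For a measure or a nonnegative function $\sigma$ on $I$, and $t\in[-3\tau,-2\tau]$, put
\[
\sigma^*(t)=\sup_{0<s\le\tau}s^{-1}\sigma([t-s,t+s]).
\]
The weak $(1,1)$ maximal inequality gives $|\{\sigma^*>\alpha\}|\le C\sigma(I)/\alpha$. Integrating in $\alpha$ gives $\int(\sigma^*)^{1/2}dt\le C(\tau\sigma(I))^{1/2}$.

Let $d_j(t)=\delta_jm_{\delta_j}(t)^2$. By \eqref{square} and Lemma \ref{lem:N}, $\sum_jd_j\le CN$. So the Cauchy--Schwarz inequality and \eqref{small} give
\[
\int_{-3\tau}^{-2\tau}\sum_{j=0}^n(d_j^*)^{1/2}\,dt\le C\big(\tau(n+1)\nu(I)\big)^{1/2}\le C\gamma\tau^{1/2}.
\]
Also, the set where $\nu^*>V$ or $N>V$ has measure at most $C\nu(I)/V\le C\gamma\tau$. If $\gamma$ is small, we can therefore find a non-singular time $t_0\in[-3\tau,-2\tau]$ with
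\begin{equation}\label{good}
N(t_0)\le V,\qquad\nu^*(t_0)\le V,\qquad\sum_{j=0}^nd_j^*(t_0)^{1/2}\le C\gamma\tau^{-1/2}.
\end{equation}
Put $a=X(t_0)$. By \eqref{nu} and Lemma \ref{lem:edge}, for small $\tau$,
\begin{equation}\label{cone}
X(t)\le a+V|t-t_0|\quad\text{for }|t-t_0|\le\tau,\qquad a\ge X(0)-\gamma\ge-1 .
\end{equation}

\emph{The iteration.} For $0\le j\le n$ put
\[
w_j=V+\lambda_0^{1/2}\big(d_j^*(t_0)+2\delta_j^{-1}\big)^{1/2},
\]
and define
\[
W_0=\frac\gamma\tau+w_0,\qquad W_{j+1}=\frac{W_j}2+w_{j+1},\qquad s_j=\frac{\delta_j}{W_j},\qquad\lambda_{j+1}=\lambda_j-KW_j .
\]
Then $s_0\le\tau$ and $s_{j+1}\le s_j/2$. By \eqref{good},
\[
\sum_{j=0}^nW_j\le\frac{2\gamma}\tau+2\sum_{j=0}^nw_j\le C\Big(\frac\gamma\tau+\ell V+\Big(\frac V\tau\Big)^{1/2}\Big)\le\frac{C\gamma}\tau,
\]
provided that $\ell\ge1/\gamma$. We now fix $\gamma$ so small that $K\sum_jW_j\le\lambda_0/4$ and $c_0/(200\gamma)\ge10$. In particular $\lambda_j\ge\lambda_0/2$ for all $j\le n+1$.

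We check \eqref{hyp} for $(\delta,s,\lambda)=(\delta_j,s_j,\lambda_j)$. The first condition follows from \eqref{cone} and $W_j\ge V$. The second holds for small $\tau$, since $\lambda_j\delta_j\ge\lambda_0/(80V)\ge c\ell$. The third holds since $KW_j\le\lambda_0/4$. For the fourth,
\[
\int_{t_0-s_j}^{t_0+s_j}(m_{\delta_j}^2+\delta_j^{-2})\,dt\le\frac{d_j^*(t_0)+2\delta_j^{-1}}{W_j}\le\frac{W_j}{\lambda_0}\le\frac{W_j}{\lambda_j}.
\]
By Lemma \ref{lem:start} and \eqref{cone}, $\Phi(\lambda_0,a+20\delta_0,t)\le\tau^{-5}$ for $|t-t_0|\le s_0$. Since $5\delta_j=20\delta_{j+1}$, we can apply Lemma \ref{lem:step} for $j=0,\dots,n$ in turn. As $5\delta_n\le1/(2V)$, we arrive at
\begin{equation}\label{final}
\Phi\Big(\frac{\lambda_0}2,\ a+\frac1{2V},\ t_0\Big)\le\tau^{-5}.
\end{equation}

\emph{The contradiction.} Let $x^*$ be a maximum point of $h(\cdot,t_0)$. Since $t_0$ is non-singular and $a>-2$, we have $x_1^*-a=|\zeta(x^*,t_0)|^{-1/2}$. By \eqref{good} and Lemma \ref{lem:N},
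\[
x_1^*-a\ge\frac1V,\qquad|\zeta(x^*,t_0)|\ge\frac14,\qquad\|\nabla\zeta(\cdot,t_0)\|_\infty\le V^3 ,
\]
where the second bound uses $x_1^*-a\le2$. On the ball of radius $V^{-3}/8$ about $x^*$ we thus have $|\zeta|\ge\frac18$ and $x_1-a\ge3/(4V)$. The left side of \eqref{final} is therefore at least
\[
cV^{-9/2}e^{\lambda_0/(8V)}\ge c\,\tau^{9/2}\,\tau^{-c_0/(200\gamma)}\ge c\,\tau^{-11/2}.
\]
For small $\tau$ this contradicts \eqref{final}. So there is no singular point at time $T$, and the proof is complete. \qed

\medskip
\noindent\textbf{Remarks:} The argument is borderline. There are about $\ell$ scales, and the motion of the edge costs $V$ on each of them. This is affordable only because of the factor $1/\ell$ in \eqref{small}. The cost of the drift is affordable because \eqref{square} is a square sum over the scales, rather than a supremum.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:eps}:} If the theorem fails for some $M$, there are solutions $(u_k,p_k)$ satisfying the first bound, with $\|\curl u_k(\cdot,0)\|_{H^{-3}(B_{1/2})}\le1/k$ and $\|u_k\|_{L^\infty(Q_{1/k})}>k$. Let $u$ be a limit given by Lemma \ref{lem:comp}. Then $\curl u(\cdot,0)=0$ in $B_{1/2}$, so $(0,0)$ is regular for $u$ by Theorem \ref{thm:main}. By Lemma \ref{lem:comp}, along the subsequence the $u_k$ are uniformly bounded in a fixed cylinder $Q_r$. This is a contradiction. \qed

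\section{Blow-up criteria and backward uniqueness}
For a suitable weak solution and a point $(x_0,T)$ we put
\[
E(r)=\frac1{r^2}\int_{Q_r(x_0,T)}\big(|u|^3+|p|^{3/2}\big),\qquad e(r)=\frac1{r^2}\int_{B_r(x_0)}|u(x,T)|\,dx .
\]
Both quantities are scale invariant. Theorem \ref{thm:eps} shows that $E(r)\le M$ and $e(r)\le c(M)$ imply $|u|\le C(M)/r$ in $Q_{r/C(M)}(x_0,T)$. This gives the following corollary at once.

\begin{corollary}\label{cor:scales}
Suppose that $\sup_kE(r_k)<\infty$ and $e(r_k)\to0$ for some sequence $r_k$.

\noindent{\rm(i)} If $r_k\to0$, then $(x_0,T)$ is regular.

\noindent{\rm(ii)} If $u$ is defined in $\R^3\times(-\infty,T)$ and $r_k\to\infty$, then $u\equiv0$.
\end{corollary}

For example, if $(x_0,T)$ is singular and $u(\cdot,T)$ is in $L^3$ near $x_0$, then $E(r)\to\infty$ as $r\to0$. Part (ii) may be compared with the Liouville theorems in \cite{AB3}.

We turn to the setting of \cite{JS1}. Let $u_0\in L^3(\R^3)$ be divergence free, and suppose that its mild solution $u$ has a finite maximal time $T$. It is shown in \cite[Section 3]{JS1} that $u$ is suitable up to time $T$ and has a singular point there. It is also shown that $u$ is the sum of a function in $L^\infty(0,T;L^3)$ and a function in $L^\infty(0,T;L^2)\cap L^2(0,T;\dot H^1)$. In particular,
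\begin{equation}\label{global}
u\in L^3(\R^3\times(0,T)),\qquad\sup_{t<T}\,\sup_{x_0}\,\sup_{R\ge1}\frac1R\int_{B_R(x_0)}|u(x,t)|^2dx<\infty .
\end{equation}

\begin{theorem}\label{thm:limit}
Let $(x_0,T)$ be any singular point of this solution. For $k\ge0$ put
\[
a_k(t)=2^k\int_{B_{2^{-k}}(x_0)}|u(x,t)|^2\,dx .
\]
Then $\sum_ka_k(t)^q\to\infty$ as $t\uparrow T$, for every $0<q<\infty$. If $e(r)\to0$ as $r\to0$, then also $\sup_ka_k(t)\to\infty$.
\end{theorem}

The case $q=1$ is \eqref{weighted}. By Hardy's inequality, $\sum_ka_k^{q/2}\le C\|u\|^q_{L^{3,q}(B_1(x_0))}$ for $3\le q<\infty$, so the theorem contains the blow-up of the local $L^3$ and Lorentz norms. Unlike those norms, $\sum_k a_k^q$ gives no scale-invariant control near any point other than $x_0$.

\medskip
\noindent\textbf{Proof:} If the sum is bounded along a sequence $t_j\uparrow T$, then $\sum_ka_k(T)^q<\infty$ by weak lower semicontinuity, and hence $e(r)\to0$. So it is enough to prove the last assertion. Take $x_0=0$ and suppose that $\sup_ka_k(t_j)$ is bounded. By \eqref{global}, there is $\alpha\ge1$ with
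\[
\int_{B_R}|u(x,t_j)|^2dx\le\alpha R\qquad\text{for all }R>0\text{ and all }j.
\]
We propagate this bound by a form of the local energy estimate in \cite[Lemma 2.1]{JS1} that is centered at one point; compare \cite{BKT,KMT}. Let $r=\sqrt{T-t_j}$, let $\Lambda\ge1$, and put
\[
\Gamma(t)=\sup_{R\ge\Lambda r}\frac1{R^2}\int_{t_j}^t\int_{B_R}|u|^3 .
\]
By \eqref{global}, $\Gamma$ is continuous on $[t_j,T]$, and $\Gamma(t_j)=0$.

The pressure is $p=(-\Delta)^{-1}\dv\dv(u\otimes u)$. Splitting $u\otimes u$ into its parts in $B_{2R}$ and in dyadic shells gives $\|p\|_{L^{3/2}(B_R)}\le C\sum_{i\ge1}4^{-i}\|u\|^2_{L^3(B_{2^iR})}$. Hence, for $R\ge\Lambda r$,
\[
\int_{t_j}^t\int_{B_R}|p|^{3/2}\le CR^2\Gamma(t).
\]
The local energy inequality now gives
\[
\sup_{t_j<t'<t}\int_{B_R}|u(x,t')|^2dx+\int_{t_j}^t\int_{B_R}|\nabla u|^2\le CR(\alpha+\Gamma(t)).
\]
By the Sobolev and H\"older inequalities, $\Gamma(t)\le C\Lambda^{-1/2}(\alpha+\Gamma(t))^{3/2}$. If $\Lambda$ is large in terms of $\alpha$, continuity yields $\Gamma(T)\le1$. Thus $E(\sqrt{T-t_j})\le C\Lambda^2$ for all $j$, and Corollary \ref{cor:scales}(i) shows that $(0,T)$ is regular. This is a contradiction. \qed

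\medskip
Finally, we consider solutions without decay. We use the backward uniqueness theorem of \cite[Section 5]{ESS} in the following form: a bounded classical solution of $|\partial_t\omega-\Delta\omega|\le C(|\omega|+|\nabla\omega|)$ in $\R^3\times[t_1,t_2]$ which vanishes at time $t_2$ vanishes identically.

\begin{theorem}\label{thm:bu}
Let $(u,p)$ be a suitable weak solution in $\R^3\times(0,T)$. Suppose that, for some functions $c_{x_0}(t)$,
\[
\sup_{x_0\in\R^3}\int_0^T\int_{B_1(x_0)}\big(|u|^3+|p-c_{x_0}(t)|^{3/2}\big)\,dx\,dt<\infty .
\]
If $\omega(\cdot,T)$ vanishes in a nonempty open set, then $u$ depends only on $t$.

In particular, if $(u,p)$ is a suitable weak solution on $\mathbb T^3\times(0,T)$ and $u(\cdot,T)=0$, then $u\equiv0$.
\end{theorem}

\noindent\textbf{Proof:} By Theorem \ref{thm:main}, $\omega(\cdot,T)=0$ in $\R^3$. Let $t_*$ be the infimum of the $t>0$ such that $\omega=0$ on $\R^3\times[t,T]$, and suppose that $t_*>0$. By weak continuity, $\omega(\cdot,t_*)=0$.

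Apply Theorem \ref{thm:eps}, at the scale $\min\{1,\sqrt{t_*}\}$, at every point $(x_0,t_*)$. The number $M$ can be chosen independently of $x_0$, so $u$ is bounded in a slab $\R^3\times(t_*-r^2,t_*)$. By the interior estimates of \cite{Serrin}, $\nabla u$ is bounded in a thinner slab. Equation \eqref{vort} and backward uniqueness show that $\omega=0$ there, which contradicts the choice of $t_*$.

So $t_*=0$, and $u(\cdot,t)$ is harmonic for all $t$. By the local energy inequality it is uniformly locally square integrable, and hence it is constant. In the periodic case we apply this to the lift of $u$ to $\R^3$, on the intervals $(T_1,T)$ with $T_1>0$, and use the conservation of the mean of $u$. \qed

\end{document}
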